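\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\newcommand{\sfG}{\mathsf{G}}
\newcommand{\sfH}{\mathsf{H}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\frakg}{\mathfrak{g}}
\newcommand{\frakk}{\mathfrak{k}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ind}{\operatorname{ind}}

\numberwithin{equation}{section}
\theoremstyle{plain}
  \newtheorem{theorem}{Theorem}[section]
  \newtheorem{lemma}[theorem]{Lemma}
  \newtheorem{proposition}[theorem]{Proposition}
  \newtheorem{corollary}[theorem]{Corollary}
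\theoremstyle{definition}
  \newtheorem{definition}[theorem]{Definition}
  \newtheorem{remark}[theorem]{Remark}
  \newtheorem{example}[theorem]{Example}

\title{Global presentations of effective proper Lie groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every effective orbifold is the quotient of a manifold by a compact Lie
group. We decide whether this extends to effective proper Lie groupoids
with compact orbit space. First, we show that such a groupoid comes from
a group action exactly when one of its representations contains the
adjoint representations of all isotropy groups. This is always so for
abelian isotropy. Next, we construct an effective proper Lie groupoid with
orbit space $S^5$ that is not Morita equivalent to an action of any Lie
group. A second counterexample has an orbit space of dimension two, the
least possible. Finally, we obtain a smooth algebraic stack with affine
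diagonal, trivial generic stabilizer and good moduli space $\Aff^2$ that
does not have the resolution property.
\end{abstract}

\maketitle

\section{Introduction}

Near each orbit, a proper Lie groupoid is Morita equivalent to a linear
action of a compact Lie group \cite{Wei,Zun,CrSt}. The presentation problem
asks when the whole groupoid is Morita equivalent to an action of a compact
Lie group on a manifold. This amounts to finding a representation on a vector
bundle that is faithful on all isotropy groups. For an effective orbifold the
tangent bundle is one. After partial results of Henriques and Metzler
\cite{HeMe}, Pardon \cite{Par} proved that every compact orbifold has one.

For isotropy groups of positive dimension there are counterexamples,
cf.\ \cite{LuOl,Tre10,JeMr}. All those known to us depend on a torus that is
present at every point and acts trivially on the normal spaces to the orbits.
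They therefore do not touch the direct analogue of the classical theorem:
\begin{quote}
\emph{Let $\sfG$ be a proper Lie groupoid with compact orbit space whose
isotropy groups act faithfully on the normal spaces to the orbits. Is $\sfG$
Morita equivalent to an action of a compact Lie group?}
\end{quote}
The difficulty is that the normal spaces jump in dimension, so they do not
form a vector bundle. Trentinaglia and Zhu \cite{TrZh} obtained a positive
answer when all orbits have codimension at most two; see also \cite{Tre15}
for background. To our knowledge the general case has remained open. We
settle it here.

Our approach comes from the work of Pflaum, Posthuma and Tang \cite{PPT} on
orbit spaces. To construct transversally invariant metrics, they use a
connection to let $\sfG$ act on the tangent bundle of its object manifold.
This action is not associative, cf.\ \cite{AbCr}, but it becomes a true action
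on the cokernel of the anchor. We first enlarge the anchor by a multiplicative
$1$-form, so that it becomes injective and its cokernel is a vector bundle.
This gives a necessary and sufficient condition for a presentation
(Theorem~\ref{thm:criterion} and Corollary~\ref{cor:equiv}): some
representation of $\sfG$ has to contain, at each point, the adjoint
representation of the isotropy group. The answer to the question is thus
positive whenever every isotropy group is abelian or finite.

Next, we show that the condition can fail. Here we use another feature of
\cite{PPT}. The local model and the stratum of an orbit depend only on the
abstract isomorphism class of its normal representation, and not on a
conjugacy class in an ambient group. Local models can therefore be glued in
ways that no group action allows. We obtain two effective proper Lie groupoids
with compact orbit space that are not Morita equivalent to an action of any
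Lie group, compact or not:
\begin{itemize}
\item (Theorem~\ref{thm:sphere}) The first has orbit space $S^5$ and a single
  orbit with nontrivial isotropy group, namely $\Sp(1)$. This group acts
  trivially in every representation of the groupoid.
\item (Theorem~\ref{thm:surface}) The second has an orbit space of dimension
  two. By Corollary~\ref{cor:positive} there is no example of smaller
  dimension.
\end{itemize}
The same gluing shows that the bound on the codimension in \cite{TrZh} is
sharp for general proper groupoids (Example~\ref{ex:codim3}).

Finally, we turn to the corresponding question in algebraic geometry. Smooth
Deligne--Mumford stacks with trivial generic stabilizer are quotient stacks
\cite{EHKV}. Totaro \cite{Tot} proved that a stack with affine stabilizers and
the resolution property has affine diagonal, and asked about the converse; see
also \cite{Gro}. The converse is known to fail for some singular stacks, such
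as non-torsion $\mathbb{G}_m$-gerbes over normal surfaces \cite{EHKV}. Kresch
\cite{Kre} showed that the smooth stack of rational curves with at most two
nodes is not a quotient stack, but its diagonal is not affine. A complex form
of our second example gives what appears to be the first smooth stack with
affine diagonal and without the resolution property (Theorem~\ref{thm:alg}).
It has trivial generic stabilizer and a good moduli space, and it is not a
quotient stack even Zariski locally on that space. The \'etale local structure
theorem of Alper, Hall and Rydh \cite{AHR} thus has no Zariski local version,
even for smooth stacks. Totaro's question for stacks with finite stabilizers
is not affected by our results.

Section~\ref{sec:prelim} fixes notation and describes the gluing construction.
The criterion is proved in Section~\ref{sec:criterion}, and the
counterexamples are given in Section~\ref{sec:examples}.
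Section~\ref{sec:alg} treats algebraic stacks.

\section{Representations and local models}
\label{sec:prelim}

Manifolds are Hausdorff, second countable and of pure dimension, and vector
bundles have finite constant rank. We refer to \cite{MoMr} for Lie groupoids.
Let $\sfG\rightrightarrows M$ be a Lie groupoid with source $s$ and target
$t$, where $gh$ is defined if $s(g)=t(h)$. Its Lie algebroid is
$A=(\ker ds)_{|M}$, with anchor $\rho=dt_{|A}$. The isotropy group $\sfG_x$ has
Lie algebra $\frakg_x=\ker\rho_x$. The normal space to the orbit of $x$ is
$N_x=T_xM/\rho(A_x)$. An arrow $g$ acts on normal spaces by
\begin{equation}
\label{eq:normal}
  g\cdot[ds(X)]=[dt(X)],\qquad X\in T_g\sfG .
\end{equation}
A \emph{representation} of $\sfG$ is a vector bundle $E\to M$ with a smooth
linear action of $\sfG$. Representations pull back along generalized
morphisms. A Morita equivalence identifies representations, isotropy groups
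and normal representations.

\begin{definition}
A proper Lie groupoid $\sfG$ is \emph{effective} if $\sfG_x$ acts faithfully on
$N_x$ for all $x$. It is \emph{presentable} if it is Morita equivalent to the
action groupoid of a compact Lie group. A representation $E$ is
\emph{faithful} if each $\sfG_x$ acts faithfully on $E_x$. Following
\cite{TrZh}, it is \emph{globally effective} if every element of $\sfG_x$ that
acts trivially on $E_x$ also acts trivially on $N_x$.
\end{definition}

We need the slice theorem in the following form.

\begin{theorem}[{\cite[Thm.~2.3]{Zun}, \cite[Sec.~3]{PPT}}]
\label{thm:slice}
Let $\sfG$ be proper, $x\in M$ and $K=\sfG_x$. There is a submanifold
$S\ni x$, transverse to the orbits it meets, and a diffeomorphism of $S$ onto
a $K$-invariant ball in $N_x$ under which $\sfG_{|S}\cong K\ltimes S$. The
saturation $U$ of $S$ is open, and $\sfG_{|S}\to\sfG_{|U}$ is a weak
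equivalence.
\end{theorem}

An element that acts trivially on $N_x$ fixes all of $S$. Hence $\sfG$ is
effective as soon as its isotropy is trivial on a dense open set. The next
statement is the classical frame bundle argument.

\begin{proposition}
\label{prop:frame}
A proper Lie groupoid with a faithful representation is presentable.
\end{proposition}

\begin{proof}
Averaging with a Haar system and a cut-off function gives an invariant inner
product on the representation. Let $n$ be its rank and $F$ its bundle of
orthonormal frames. The action of $\sfG$ on $F$ is free and proper, so
$F/\sfG$ is a manifold. Then $F$ is a Morita bibundle between $\sfG$ and
$\operatorname{O}(n)\ltimes(F/\sfG)$.
\end{proof}

Our obstructions come from the positivity of the Dynkin index. Let
$\Sp(1)\subset\HH$ be the group of unit quaternions, and define
\begin{equation}
\label{eq:iota}
  \iota_1,\iota_2:\Sp(1)\to\Sp(1)\times\Sp(1),\qquad
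  \iota_1(q)=(q,1),\quad \iota_2(q)=(q,q).
\end{equation}

\begin{lemma}
\label{lem:index}
Let $V$ be a finite dimensional real or complex vector space.
\begin{enumerate}[{\rm (1)}]
\item A representation $\sigma:\Sp(1)\to\GL(V)$ that is null-homotopic as a
  map is trivial.
\item If $\sigma$ is a representation of $\Sp(1)\times\Sp(1)$ on $V$ with
  $\sigma\circ\iota_1\cong\sigma\circ\iota_2$, then the second factor acts
  trivially.
\end{enumerate}
\end{lemma}

\begin{proof}
For a representation $\sigma$ of $\Sp(1)$ put
$\ind\sigma=-\tr\big(\sigma_*(\mathbf i)^2\big)$. The operator
$\sigma_*(\mathbf i)$ is skew for an invariant inner product, and
$\mathfrak{sp}(1)$ is simple. So $\ind\sigma\geq0$, with equality only if
$\sigma$ is trivial.

(1) Let $\theta$ be the Maurer--Cartan form of $\GL(V)$. The closed form
$\tr(\theta\wedge\theta\wedge\theta)$ pulls back to an invariant $3$-form on
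$\Sp(1)$. Its value on $(\mathbf i,\mathbf j,\mathbf k)$ is
$3\tr\big(\sigma_*(\mathbf i)[\sigma_*(\mathbf j),\sigma_*(\mathbf k)]\big)
=-6\ind\sigma$. If $\sigma$ is null-homotopic, this form has integral zero, so
$\ind\sigma=0$.

(2) Let $\sigma',\sigma''$ be the restrictions to the two factors. The trace of
$\sigma'_*(\mathbf i)\sigma''_*(\mathbf i)$ vanishes, because
$\sigma''_*(\mathbf i)$ is a commutator of operators that commute with
$\sigma'_*(\mathbf i)$. Therefore
$\ind(\sigma\circ\iota_2)=\ind\sigma'+\ind\sigma''$, while
$\ind(\sigma\circ\iota_1)=\ind\sigma'$. Hence $\ind\sigma''=0$.
\end{proof}

We end the section with a variant of the linking groupoid of a Morita
equivalence.

\begin{lemma}
\label{lem:glue}
Let $\sfH\rightrightarrows M$ be a proper Lie groupoid, and let
$U_1,U_2\subset M$ be disjoint invariant open sets. Let $P$ be a Morita
bibundle between $\sfH_{|U_1}$ and $\sfH_{|U_2}$, with moment maps
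$s:P\to U_1$ and $t:P\to U_2$. Assume that $(s,t):P\to M\times M$ is proper.
Then
\[
  \sfG=\sfH\sqcup P\sqcup P^{-1}
\]
is a proper Lie groupoid over $M$, with the same isotropy groups and normal
representations as $\sfH$.
\end{lemma}

\begin{proof}
Here $P^{-1}$ is a second copy of $P$ with $s$ and $t$ exchanged. Products of
arrows of $\sfH$ with elements of $P$ or $P^{-1}$ are given by the two actions.
If $p,p'\in P$ have the same source, then $p'p^{-1}$ is the unique $h\in\sfH$
with $p'=hp$. If they have the same target, then $p^{-1}p'$ is the unique
$h\in \sfH$ with $p'=ph$. These maps are smooth because both actions are
principal. No two elements of $P$ are composable, as $U_1\cap U_2=\emptyset$.
Associativity follows from the fact that the two actions commute. The map
$(s,t)$ is proper on each of the three pieces. Finally, $\sfH$ is an open
subgroupoid of $\sfG$ that contains all isotropy groups.
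\end{proof}

\begin{example}
\label{ex:tubes}
Let a compact Lie group $G$ act on $M$. Let $H$ be a compact Lie group with two
embeddings $\kappa_1,\kappa_2:H\to G$, and let $Z$ be an $H$-manifold. Suppose
that $\tau_j:G\times_{\kappa_j}Z\to M$, $j=1,2$, are equivariant open
embeddings with disjoint images $U_j$. Suppose also that the map
\begin{equation}
\label{eq:proper}
  Z\to M\times M,\qquad z\mapsto\big(\tau_1[1,z],\tau_2[1,z]\big)
\end{equation}
is proper. Let $P$ be the quotient of $G\times G\times Z$ by the free action
\[
  h\cdot(g_2,g_1,z)=\big(g_2\kappa_2(h)^{-1},\,g_1\kappa_1(h)^{-1},\,hz\big),
\]
and put $s[g_2,g_1,z]=\tau_1[g_1,z]$ and $t[g_2,g_1,z]=\tau_2[g_2,z]$. Left
multiplication on $g_1$ and on $g_2$ makes $P$ a Morita bibundle between
$G\ltimes U_1$ and $G\ltimes U_2$. As $G$ is compact, properness of
\eqref{eq:proper} implies that of $(s,t)$. So Lemma~\ref{lem:glue} yields a
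proper Lie groupoid $\sfG\supset G\ltimes M$.

Now let $z\in Z$ be fixed by $H$. The arrow $[1,1,z]$ then conjugates
$\kappa_1(h)$ into $\kappa_2(h)$ for all $h\in H$. Assume that, for $j=1,2$,
the point $\tau_j[1,z]$ is joined to a point $o_j$ by a path of points fixed by
$\kappa_j(H)$. For any representation $E$ of $\sfG$, the multiplicities of the
$H$-modules $\kappa_j^*E_m$ are constant along these paths. Hence
\begin{equation}
\label{eq:match}
  \kappa_1^*E_{o_1}\cong\kappa_2^*E_{o_2}.
\end{equation}
\end{example}

\section{A criterion for presentability}
\label{sec:criterion}

The main result of this section is the following.

\begin{theorem}
\label{thm:criterion}
Let $\sfG\rightrightarrows M$ be a proper Lie groupoid with compact orbit
space. Assume that $\sfG$ has a representation $R$ such that, for every
$x\in M$, the adjoint representation $\frakg_x$ of $\sfG_x$ embeds into a
direct sum of copies of $R_x$. Then $\sfG$ has a representation $E$ such that
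$N_x$ is a quotient of the $\sfG_x$-module $E_x$ for every $x$. In particular,
$E$ is globally effective.
\end{theorem}

\begin{remark}
For a proper \'etale groupoid one can take $R=0$, and the proof gives $E=TM$.
The theorem thus contains the classical argument for effective orbifolds.
\end{remark}

\subsection{Multiplicative forms}
We write $X\cdot Y$ for the product in the tangent groupoid
$T\sfG\rightrightarrows TM$, and $0_g$ for the zero vector at $g$. Let $R$ be a
representation of $\sfG$. As in \cite{CSS}, a form
$\alpha\in\Omega^1(\sfG,t^*R)$ is called \emph{multiplicative} if
\begin{equation}
\label{eq:mult}
  \alpha(X\cdot Y)=\alpha(X)+g\cdot\alpha(Y)
\end{equation}
for all composable $X\in T_g\sfG$ and $Y\in T_h\sfG$. Such a form vanishes on
the units of $T\sfG$, since these satisfy $X\cdot X=X$.

\begin{lemma}
\label{lem:coker}
Let $\alpha\in\Omega^1(\sfG,t^*R)$ be multiplicative and injective on every
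$\frakg_x$. Then
\[
  j=(\rho,\alpha_{|A}):A\to TM\oplus R
\]
is fiberwise injective, and $E=\operatorname{coker}j$ is a representation of
$\sfG$. The projections $E_x\to N_x$ are surjective and equivariant.
\end{lemma}

\begin{proof}
The kernel of $j_x$ is $\frakg_x\cap\ker\alpha=0$, so $E$ is a vector bundle.
Let $g$ be an arrow from $x$ to $y$, and let $(v,r)\in T_xM\oplus R_x$. Choose
$X\in T_g\sfG$ with $ds(X)=v$, and put
\begin{equation}
\label{eq:action}
  \Lambda_g(v,r)=\big[\,dt(X),\ g\cdot r+\alpha(X)\,\big]\in E_y .
\end{equation}
Two choices of $X$ differ by $a\cdot0_g$ for some $a\in A_y$. We have
$dt(a\cdot0_g)=\rho(a)$, and $\alpha(a\cdot0_g)=\alpha(a)$ by \eqref{eq:mult}.
So the pair in \eqref{eq:action} changes by $j(a)$, and $\Lambda_g$ is a well
defined linear map.

Next let $a\in A_x$, and let $a^{-1}$ be its inverse in $T\sfG$. Then
$ds(a^{-1})=\rho(a)$, $dt(a^{-1})=0$ and $\alpha(a^{-1})=-\alpha(a)$. The vector
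$X=0_g\cdot a^{-1}$ therefore satisfies
\[
  ds(X)=\rho(a),\qquad dt(X)=0,\qquad \alpha(X)=-g\cdot\alpha(a).
\]
Hence $\Lambda_g(j(a))=0$, and $\Lambda_g$ descends to a map $E_x\to E_y$.

For a unit arrow we may take $X$ to be a unit of $T\sfG$, so units act as the
identity. For composable $g,h$ choose $Y\in T_h\sfG$ with $ds(Y)=v$, and then
$X\in T_g\sfG$ with $ds(X)=dt(Y)$. Computing $\Lambda_{gh}$ with $X\cdot Y$ gives
\[
  \Lambda_{gh}[v,r]
  =\big[dt(X),\ gh\cdot r+g\cdot\alpha(Y)+\alpha(X)\big]
  =\Lambda_g\Lambda_h[v,r].
\]
The action is smooth, because $X$ can be chosen by a smooth splitting of $ds$.
The last claim follows by comparing \eqref{eq:action} with \eqref{eq:normal}.
\end{proof}

\begin{remark}
Once a splitting of $ds$ is fixed, the first component of \eqref{eq:action} is
the non-associative action on $TM$ used in \cite[Sec.~3]{PPT}. There it is
passed to the family of normal spaces. The form $\alpha$ serves to make the
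quotient have constant rank.
\end{remark}

\begin{lemma}
\label{lem:forms}
Let $\sfG$ be proper and $x\in M$, and suppose that $\frakg_x$ embeds
equivariantly into $R_x^{k}$. Then there is a multiplicative form in
$\Omega^1(\sfG,t^*R^k)$ that is injective on $\frakg_y$ for all $y$ in an
invariant neighborhood of $x$.
\end{lemma}

\begin{proof}
Let $K$, $S$ and $U$ be as in Theorem~\ref{thm:slice}, and put
$\frakk=\frakg_x$ and $Q=s^{-1}(S)$. Right multiplication by
$\sfG_{|S}\cong K\ltimes S$ makes $t:Q\to U$ a principal $K$-bundle. The groupoid
$\sfG_{|U}$ acts on $Q$ from the left, commuting with $K$. Hence
$\ad Q=Q\times_K\frakk$ is a representation of $\sfG_{|U}$.

Choose a principal connection $\omega\in\Omega^1(Q,\frakk)$. For $g\in\sfG_{|U}$
and $X\in T_g\sfG$, pick $q\in Q$ with $t(q)=s(g)$ and $Y\in T_qQ$ with
$dt(Y)=ds(X)$. Put
\[
  \beta(X)=\big[\,gq,\ \omega(X\cdot Y)-\omega(Y)\,\big]\in(\ad Q)_{t(g)} .
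\]
If $Y$ is changed by the fundamental vector of some $\xi\in\frakk$, then so is
$X\cdot Y$, and both terms change by $\xi$. Independence of $q$ follows from
the equivariance of $\omega$. So $\beta$ is a smooth $1$-form on $\sfG_{|U}$. It
is multiplicative, since
\[
  \omega(X\cdot X'\cdot Y)-\omega(Y)
  =\big(\omega(X\cdot X'\cdot Y)-\omega(X'\cdot Y)\big)
  +\big(\omega(X'\cdot Y)-\omega(Y)\big).
\]
For $0\neq X\in\frakg_y$ we may take $Y=0_q$. Then $X\cdot0_q$ is a nonzero
vertical vector of $Q$, so $\beta(X)\neq0$.

Extend the given embedding to a bundle map
$\lambda:S\times\frakk\to R^k_{|S}$ with compact support in $S$, and average it
over $K$. This does not change $\lambda_x$, so $\lambda$ is injective near $x$.
The formula $[q,\xi]\mapsto q\cdot\lambda_{s(q)}(\xi)$ defines an equivariant
bundle map $\widetilde\lambda:\ad Q\to R^k_{|U}$, which is injective over an
invariant neighborhood of $x$. It vanishes outside the saturation of a compact
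subset of $S$, and this saturation is closed in $M$ by properness. Hence
$\widetilde\lambda\circ\beta$ extends by zero to the required form on $\sfG$.
\end{proof}

\subsection{Proof of the criterion and consequences}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Finitely many of the invariant neighborhoods in Lemma~\ref{lem:forms} cover
$M$. The direct sum of the corresponding forms is multiplicative, takes values
in some $R^n$, and is injective on every isotropy Lie algebra. Now apply
Lemma~\ref{lem:coker}.
\end{proof}

\begin{corollary}
\label{cor:equiv}
For an effective proper Lie groupoid $\sfG$ with compact orbit space, the
following are equivalent:
\begin{enumerate}[{\rm (1)}]
\item $\sfG$ is presentable.
\item $\sfG$ is Morita equivalent to the action groupoid of some Lie group.
\item $\sfG$ has a representation $R$ such that every $\frakg_x$ embeds
  equivariantly into a direct sum of copies of $R_x$.
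\item $\sfG$ has a faithful representation.
\end{enumerate}
\end{corollary}

\begin{proof}
Clearly (1) implies (2). If a Lie group $L$ acts on $Y$, then
$Y\times\operatorname{Lie}(L)$ with the adjoint action is a representation as
in (3). Theorem~\ref{thm:criterion} shows that (3) implies (4), and
Proposition~\ref{prop:frame} that (4) implies (1).
\end{proof}

\begin{corollary}
\label{cor:positive}
Let $\sfG$ be a proper Lie groupoid with compact orbit space.
\begin{enumerate}[{\rm (1)}]
\item If the identity component of every isotropy group is central in that
  group, then $\sfG$ has a globally effective representation. If $\sfG$ is
  moreover effective, it is presentable.
\item If $\sfG$ is effective and its orbit space has dimension at most one,
  then $\sfG$ is presentable.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), take for $R$ the trivial line bundle with the trivial action.

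For (2), let $K=\sfG_x$ be nontrivial, and let $S$ and $U$ be as in
Theorem~\ref{thm:slice}. Since $K$ acts faithfully on $N_x$ and
$\dim N_x/K\leq1$, it is transitive on the unit sphere. The stabilizer of a
nonzero vector then acts trivially on the normal space to its orbit, which is
the radial line. By effectiveness this stabilizer is trivial. Thus, over the
complement in $U$ of the orbit of $x$, the groupoid is Morita equivalent to an
open interval, and all its representations there are trivial. The
representation $\ad Q$ from Lemma~\ref{lem:forms} can therefore be glued to a
trivial representation on the complement of that orbit in $M$. This gives a
representation of $\sfG$ with fiber $\frakg_x$ at $x$. The same description
and compactness show that only finitely many orbits have nontrivial isotropy.
The direct sum of the resulting representations satisfies (3) in
Corollary~\ref{cor:equiv}.
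\end{proof}

\begin{remark}
We do not know whether part (1) remains true if the identity components are
only assumed to be abelian, as in $\operatorname{O}(2)$.
\end{remark}

\section{Effective groupoids without a presentation}
\label{sec:examples}

\subsection{An isolated singular orbit}
The first example is a quaternionic relative of the teardrop orbifold. The
teardrop is presentable, but its relative is not.

\begin{theorem}
\label{thm:sphere}
There is an effective proper Lie groupoid $\sfG$ with the following
properties:
\begin{enumerate}[{\rm (1)}]
\item The orbit space is homeomorphic to $S^5$. One orbit has isotropy group
  $\Sp(1)$, and all other orbits have trivial isotropy.
\item In every representation of $\sfG$, all isotropy groups act trivially.
\item Every generalized morphism from $\sfG$ to the action groupoid of a Lie
  group is trivial on isotropy groups. In particular, $\sfG$ is not Morita
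  equivalent to an action groupoid.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $K=\Sp(1)$ act on $\HH^2$ by left multiplication. The Hopf map
\[
  h:\HH^2\to\R\oplus\HH=\R^5,\qquad h(y,z)=\big(|y|^2-|z|^2,\ 2\bar yz\big)
\]
is invariant, and it restricts to a principal $K$-bundle
$\HH^2\setminus0\to\R^5\setminus0$. Write $S^5=\R^5\cup\{\infty\}$ and
$W=S^5\setminus\{0\}$, and put
\[
  M=\HH^2\sqcup(K\times W).
\]
The group $K$ acts on the second component by left multiplication on $K$. Let
$\pi:M\to S^5$ be $h$ on the first component and the projection on the second.
The invariant open sets $U_1=\HH^2\setminus0$ and $U_2=K\times(\R^5\setminus0)$
are principal $K$-bundles over the same base. Their fiber product
\[
  P=\{(m,m')\in\HH^2\times(K\times W)\mid\pi(m)=\pi(m')\}
\]
is therefore a Morita bibundle between $K\ltimes U_1$ and $K\ltimes U_2$. It is
closed in $M\times M$. So Lemma~\ref{lem:glue}, applied to $K\ltimes M$, gives
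a proper Lie groupoid $\sfG$.

(1) The orbits of $\sfG$ are the fibers of $\pi$. The isotropy is trivial
except at $0\in\HH^2$, where $K$ acts faithfully on $N_0=\HH^2$. The unit ball
of $\HH^2$, together with $\{1\}\times\{w\in W\mid |w|\geq1\}$, is a compact
set that meets every orbit. Hence $\pi$ induces a homeomorphism of the orbit
space onto $S^5$.

(2) Let $E$ be a representation of rank $n$, and let $\sigma:K\to\GL(E_0)$ be
the action at the origin. As $W$ is contractible, $E$ has a frame over
$\{1\}\times W$. For $m\in\HH^2\setminus0$ there is exactly one arrow from
$(1,h(m))$ to $m$, and it depends smoothly on $m$. These arrows carry the frame
to a frame of $E$ over $\HH^2\setminus0$, which is $K$-invariant by their
uniqueness.

On the other hand, radial parallel transport for a $K$-invariant connection
gives an equivariant isomorphism $E_{|\HH^2}\cong\HH^2\times E_0$. The invariant
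frame then becomes a smooth map
\[
  \Phi:\HH^2\setminus0\to\operatorname{Iso}(\R^n,E_0)
  \quad\text{with}\quad\Phi(qm)=\sigma(q)\Phi(m)\quad\text{for all }q\in K.
\]
Fix $m\neq0$. The map $q\mapsto qm$ is null-homotopic in $\HH^2\setminus0$,
because $\pi_3(S^7)=0$. So $\sigma(q)=\Phi(qm)\Phi(m)^{-1}$ is null-homotopic,
and $\sigma$ is trivial by Lemma~\ref{lem:index}.

(3) A generalized morphism $\sfG\to L\ltimes Y$ induces a homomorphism
$f:K\to L$. The representation $Y\times\operatorname{Lie}(L)$ pulls back to a
representation of $\sfG$ in which $K$ acts by $\operatorname{Ad}\circ f$. By
(2), the image of $\mathfrak{sp}(1)$ is central in $\operatorname{Lie}(L)$.
Since $\mathfrak{sp}(1)$ is perfect and $K$ is connected, $f$ is trivial.
\end{proof}

\begin{remark}
By \cite{Tre10}, the Tannakian bidual of a proper Lie groupoid is its quotient
by the common kernel of all representations, and the quotient map is a
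submersion whenever the bidual is a Lie groupoid. In our example the bidual is
the equivalence relation defined by $\pi$. Its source fiber at the origin is a
point, while the nearby source fibers have dimension three. So the bidual of a
proper Lie groupoid need not be a Lie groupoid.
\end{remark}

\subsection{Joining two strata}
In a group action, orbits with non-conjugate isotropy groups lie in different
strata. In a groupoid, two such orbits can be brought into one stratum if
their normal representations are abstractly isomorphic, that is, if they have
the same normal orbit type in the sense of \cite[Sec.~5]{PPT}.

\begin{theorem}
\label{thm:surface}
There is an effective proper Lie groupoid with compact connected orbit space
of dimension two that is not Morita equivalent to an action groupoid. It has an
isotropy group $\Sp(1)\times\Sp(1)$ whose second factor acts trivially in every
representation.
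\end{theorem}

\begin{proof}
Let $G=\Sp(1)\times\Sp(1)$ act on the unit sphere
$S^8\subset\HH\oplus\HH\oplus\R$ by
\begin{equation}
\label{eq:quiver}
  (g_1,g_2)\cdot(x,y,w)=(g_1xg_2^{-1},\ g_2y,\ w).
\end{equation}
The action is free where $x$ and $y$ are both nonzero, so it is effective and
its orbit space has dimension two. The point $o=(0,0,1)$ is fixed.

The points $p_1=(0,1,0)$ and $p_2=(1,0,0)$ have isotropy groups
$\iota_1(\Sp(1))$ and $\iota_2(\Sp(1))$, with $\iota_j$ as in \eqref{eq:iota}.
Their orbits are great $3$-spheres at distance $\pi/2$ from each other. The
normal spaces are $\{(x,0,w)\}$ and $\{(0,y,w)\}$. We identify both with
$N=\HH\oplus\R$. In both cases $\Sp(1)$ then acts through $\iota_j$ by left
multiplication on $\HH$.

Let $M\subset S^8$ be the set of points at distance more than $1/8$ from both
orbits. Put $Z=\{v\in N\mid 1/2<|v|<2\}$ and
\[
  \tau_1[g,v]=g\cdot\exp_{p_1}\Big(\frac{v}{4}\Big),\qquad
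  \tau_2[g,v]=g\cdot\exp_{p_2}\Big(\frac{v}{4|v|^2}\Big).
\]
These are equivariant open embeddings $G\times_{\iota_j}Z\to M$ with disjoint
images. The point $\tau_1[1,v]$ leaves every compact subset of $M$ as
$|v|\to1/2$, and $\tau_2[1,v]$ does so as $|v|\to2$. So \eqref{eq:proper} is
proper, and Example~\ref{ex:tubes} gives an effective proper Lie groupoid $\sfG$
over $M$. Its orbit space is connected and of dimension two. It is compact,
because every orbit of $\sfG$ contains a point at distance at least $1/4$ from
both $Gp_1$ and $Gp_2$.

The vector $e=(0,1)\in Z$ is fixed by $\Sp(1)$. The arc $\exp_{p_j}(re)$, for
$1/4\leq r\leq\pi/2$, lies in $M$, is fixed by $\iota_j(\Sp(1))$, and joins
$\tau_j[1,e]$ to $o$. By \eqref{eq:match}, every representation $E$ of $\sfG$
satisfies $\iota_1^*E_o\cong\iota_2^*E_o$. Lemma~\ref{lem:index} shows that the
second factor of $\sfG_o=G$ acts trivially on $E_o$. So $\sfG$ has no faithful
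representation, and Corollary~\ref{cor:equiv} completes the proof.
\end{proof}

Trentinaglia and Zhu \cite{TrZh} show that a connected proper Lie groupoid,
effective or not, has a globally effective representation if its orbits have
codimension at most two. The next example shows that this fails in codimension
three. It is not effective, and it uses the older mechanism of a torus with
infinite monodromy, cf.\ \cite{LuOl}. The monodromy group is the Weyl group of
a Kac--Moody algebra of rank two.

\begin{example}
\label{ex:codim3}
Let $G=\SO(3)\times S^1$ act on $M=\R^3\sqcup\R^3$ through $\SO(3)$, and let
$o_1,o_2$ be the two origins. The stabilizer of $e_3$ is the torus
$H=\SO(2)\times S^1$. Let $\kappa_1:H\to G$ be the inclusion, and let $\kappa_2$
be its composition with the automorphism of $H$ that acts on the character
lattice $\Z^2$ by
$\Theta=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Let $H$ act
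trivially on $Z=(0,\infty)$. Put $\tau_1[g,z]=g\cdot ze_3$ in the first copy of
$\R^3$, and $\tau_2[g,z]=g\cdot z^{-1}e_3$ in the second. Example~\ref{ex:tubes}
gives a proper Lie groupoid whose orbit space is a compact interval and whose
orbits have codimension one or three.

Let $E$ be a representation. The weights of each $E_{o_j}$ are invariant under
the Weyl reflection $r=\operatorname{diag}(-1,1)$. By \eqref{eq:match}, the
weights of $E_{o_1}$ are also invariant under $\Theta r\Theta^{-1}$, and hence
under
\[
  r\,\Theta r\Theta^{-1}=\begin{pmatrix}3&-4\\-2&3\end{pmatrix}.
\]
This matrix has eigenvalues $3\pm2\sqrt2$, so its only finite orbit in $\Z^2$ is
$\{0\}$. Thus $G$ acts trivially on $E_{o_1}$. Since it acts nontrivially on
$N_{o_1}=\R^3$, the representation $E$ is not globally effective.
\end{example}

\section{The resolution property for smooth algebraic stacks}
\label{sec:alg}

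In this section we work over $\C$. A noetherian algebraic stack has the
\emph{resolution property} if every coherent sheaf on it is a quotient of a
vector bundle. For good moduli spaces we refer to \cite{Alp}, from which we use
two facts. First, $[\operatorname{Spec}C/G]\to\operatorname{Spec}C^G$ is a good
moduli space if $G$ is reductive. Second, good moduli spaces are stable under
base change and can be recognized after an \'etale cover of the target.

\begin{theorem}
\label{thm:alg}
There is a smooth algebraic stack $\calX$ of finite type with affine diagonal,
together with a good moduli space $\pi:\calX\to\Aff^2$ and a point
$p\in\Aff^2$, such that:
\begin{enumerate}[{\rm (1)}]
\item $\pi$ restricts to an isomorphism from a dense open substack onto the
  complement of a nodal cubic.
\item For every Zariski neighborhood $W$ of $p$, the stack $\pi^{-1}(W)$ does
  not have the resolution property, and it is not a quotient of an algebraic
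  space by an algebraic group.
\end{enumerate}
In particular, $\calX$ itself has neither of these two properties.
\end{theorem}

\begin{remark}
The local model is the complexification of \eqref{eq:quiver}, with $\HH$
replaced by the space $\Mat_2$ of $2\times2$ matrices. The two strata that were
joined in Theorem~\ref{thm:surface} become the two branches of an irreducible
nodal curve. The idea of treating these branches differently, \'etale locally,
is that of Hironaka's non-projective threefolds, cf.\ \cite[App.~B]{Har}.
\end{remark}

\subsection{The two charts}
Let $B=\Aff^2$ have coordinates $(a,b)$, and put $f=a^2(1-a)-b^2$. The cubic
$D=\{f=0\}$ is irreducible, and its only singular point is $p=(0,0)$. Put
$B^\circ=B\setminus\{p\}$ and
\[
  Y=\{(c,m)\in B\times\Mat_2\mid\det m=f(c)\},\qquad\calY=[Y/\SL_2],
\]
where $\SL_2$ acts by left multiplication on $m$. The differential of
$\det m-f(c)$ vanishes on $Y$ only over $p$, so $\calY$ is smooth over the open
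set $B^\circ$. The map $\calY\to B$ is a base change of
$\det:[\Mat_2/\SL_2]\to\Aff^1$. It is thus a good moduli space, and an
isomorphism over $B\setminus D$.

To separate the branches of $D$, let $B'$ be the open subset
$w(w+1)(1-3w^2)\neq0$ of the $(w,b)$-plane. The map $B'\to B$ given by
$a=1-w^2$ is \'etale, and $p'=(1,0)$ is the only point over $p$. On $B'$ we have
\[
  f=uv,\qquad u=w-w^3+b,\quad v=w-w^3-b .
\]
The map $(u,v):B'\to\Aff^2$ is \'etale, and its only zero is $p'$. Put
$G=\SL_2\times\SL_2$ and
\[
  Z=\{(c,x,y)\in B'\times\Mat_2\times\Mat_2\mid\det x=u(c),\ \det y=v(c)\},
  \qquad\calX'=[Z/G],
\]
where $(g_1,g_2)\cdot(c,x,y)=(c,g_1xg_2^{-1},g_2y)$. The projection
$Z\to\Mat_2\times\Mat_2$ is \'etale, so $\calX'$ is smooth. Taking invariants
first for $g_1$ and then for $g_2$ gives
$\C[\Mat_2\times\Mat_2]^G=\C[\det x,\det y]$. Hence $\calX'\to B'$ is a good
moduli space. The map $(c,x,y)\mapsto(c,xy)$ and the first projection
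$G\to\SL_2$ define a morphism
\[
  \varphi:\calX'\to\calY'=\calY\times_BB'.
\]

\begin{lemma}
\label{lem:iso}
The morphism $\varphi$ is an isomorphism over $B'\setminus\{p'\}$.
\end{lemma}

\begin{proof}
Over $\{u\neq0\}$, the map $(c,x,y)\mapsto(c,xy,x)$ identifies $Z$ with the
space of triples $(c,m,x)$ with $\det m=f(c)$ and $\det x=u(c)$. The subgroup
$1\times\SL_2$ acts only on $x$, and it does so simply transitively. So
$(c,x,y)\mapsto(c,xy)$ is a principal bundle for the kernel of $G\to\SL_2$.
Over $\{v\neq0\}$ the same holds with $(c,xy,y)$ in place of $(c,xy,x)$.
\end{proof}

\subsection{Proof of the theorem}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
\textbf{Step 1. Gluing.} Let $\calX$ be the Weil restriction of $\varphi$ along
$\calY'\to\calY$. An object of $\calX$ over a scheme $T$ is thus a morphism
$T\to\calY$ together with a lift to $\calX'$ of the induced morphism
$T\times_BB'\to\calY'$. Such lifts satisfy descent, so $\calX$ is a stack. We
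claim that
\begin{equation}
\label{eq:charts}
  \calX\times_BB^\circ\cong\calY\times_BB^\circ,\qquad
  \calX\times_BB'\cong\calX',
\end{equation}
and that the projection $\calX\to\calY$ becomes the identity and $\varphi$,
respectively.

If $T$ maps to $B^\circ$, then by Lemma~\ref{lem:iso} a lift exists and is
unique up to unique isomorphism. This gives the first isomorphism. Now let
$T$ be a $B'$-scheme. As $B'\to B$ is \'etale and separated, the graph of
$T\to B'$ is open and closed in $T\times_BB'$. Its complement maps to
$B'\setminus\{p'\}$, because $p'$ is the only point over $p$. By
Lemma~\ref{lem:iso} again, a lift over $T\times_BB'$ is the same as a lift over
the graph. This gives the second isomorphism.

The map $B^\circ\sqcup B'\to B$ is an \'etale cover. By \eqref{eq:charts}, the
stack $\calX$ therefore admits a representable smooth surjection from a smooth
scheme of finite type. So it is a smooth algebraic stack of finite type. On both
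charts, the map $\pi:\calX\to B$ is a good moduli space with affine diagonal.
These properties are \'etale local on $B$, and $B$ is separated. Hence $\pi$ is
a good moduli space and $\calX$ has affine diagonal. The locus $f\neq0$ is dense
in both charts, which proves (1).

\medskip\noindent
\textbf{Step 2. Vector bundles.} The point $(p',0,0)\in Z$ is fixed by $G$. It
defines a closed substack $\xi\cong[\operatorname{Spec}\C/G]$ of the fiber
$\pi^{-1}(p)$, and hence of $\calX$. Let $E$ be a vector bundle on
$\pi^{-1}(W)$. We show that the second factor of $G$ acts trivially on $E_\xi$.

For $c\in D\cap W\cap B^\circ$, the point $(c,0)\in Y$ is fixed by $\SL_2$. By
the first isomorphism in \eqref{eq:charts}, the fibers of $E$ at these points
form a family of $\SL_2$-modules over the curve $D\cap W\cap B^\circ$. This curve
is connected, since $D$ is irreducible. So all these modules are isomorphic to
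a single one, say $V$.

Define $\iota_1,\iota_2:\SL_2\to G$ as in \eqref{eq:iota}. Let $F_j$ be the
fixed locus of $\iota_j(\SL_2)$ in the part of $Z$ over $W$. Then $F_1$ is
given by $x=0$, and $F_2$ by $y=0$ and $x$ scalar. Both are \'etale over the
corresponding linear subspaces of $\Mat_2\times\Mat_2$, and \'etale maps are
open. So the connected component of $(p',0,0)$ in $F_1$ contains a point $z_1$
with $\det y\neq0$, and that in $F_2$ contains a point $z_2$ with
$\det x\neq0$. In both cases $xy=0$, so $z_j$ maps to a point $(c,0)\in Y$ with
$c\in D\cap W\cap B^\circ$. The composition of $\iota_j$ with the first
projection is the identity of $\SL_2$. Therefore
\[
  \iota_j^*E_\xi\cong\iota_j^*E_{z_j}\cong V,\qquad j=1,2.
\]
Restrict to the Zariski dense subgroup $\Sp(1)\times\Sp(1)\subset G$. By
Lemma~\ref{lem:index}, the second factor of $G$ acts trivially on $E_\xi$.

\medskip\noindent
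\textbf{Step 3. Conclusion.} The standard representation of the second factor
of $G$ is a coherent sheaf on $\xi$, and hence on $\pi^{-1}(W)$. By Step 2 it is
not a quotient of a vector bundle. So the resolution property fails. Finally,
suppose that $\pi^{-1}(W)$ is the quotient of an algebraic space by an
algebraic group $L$. Then $G$ embeds into $L$, and the adjoint representation of
$L$ defines a vector bundle whose fiber at $\xi$ contains
$\operatorname{Lie}(G)$. This contradicts Step 2.
\end{proof}

\end{document}
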